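\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\wt}{\mathsf a}
\newcommand{\con}{\mathsf{Con}}
\newcommand{\NI}{\mathsf{NI}}
\newcommand{\ord}{\mathsf{Ord}}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\hgt}{ht}

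\title[Sharp asymptotics for non-intersecting FK clusters]{Sharp asymptotics and Airy limit for a growing number of non-intersecting subcritical FK clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the probability that two $r$-tuples of points at distance $n$ are joined by $r$ distinct clusters of subcritical planar FK percolation with $q\ge1$. It was known up to multiplicative constants for fixed $r$. We show that it is asymptotically equal to a Karlin--McGregor determinant times a sum of products of boundary amplitudes, with a polynomial error that is uniform in $r\le n^{1/1000}$. In the same range we couple the conditioned clusters with non-intersecting Brownian bridges, so that the top clusters converge to the Airy line ensemble when $r\to\infty$. We also obtain the exact asymptotics of the supercritical truncated two-point function along an axis, for every $q\ge 1$.
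\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Below the critical temperature, an interface of the planar Ising or Potts model is a thin object that fluctuates like a Brownian bridge. The non-perturbative explanation is given by Ornstein--Zernike theory. By duality the interface is a long subcritical cluster of Fortuin--Kasteleyn (FK) percolation, and such a cluster is a concatenation of small independent pieces \cite{CIV,OV}. For one cluster, this gives the exact asymptotics of the two-point function.

The situation is harder when the cluster interacts with a wall or with other clusters, since the interaction has an attractive part that competes with entropic repulsion. Ioffe, Ott, Velenik and Wachtel \cite{IOVW} treated one cluster above a wall. D'Alimonte \cite{DAl} treated a fixed number $r$ of clusters of length $n$ that avoid each other. He showed that the probability of this event is of order $n^{-r^2/2}e^{-r\tau n}$, up to multiplicative constants, and that the scaling limit is the Brownian watermelon. More recently, Dober, Glazman and Ott \cite{DGO} obtained the watermelon with two bridges at the transition point of the Potts model with $q>4$.

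This paper goes beyond \cite{DAl} in two ways. We replace the two-sided bound by an asymptotic formula with a polynomial error. We also let $r$ grow like a power of $n$, which leads to the Airy line ensemble. For ordered random walks, the Airy limit with polynomially many paths is due to Denisov, FitzGerald and Wachtel \cite{DFW}. We are not aware of such a result for percolation clusters.

The case $r=2$ is related to the probability that two distant points lie in the same finite supercritical cluster. Campanino, Ioffe and Louidor \cite{CIL} found its exact asymptotics along an axis for planar Bernoulli percolation, and \cite{DAl} gives its order of magnitude for $q\ge1$; see \cite{AK} for Bernoulli percolation in higher dimensions. We obtain the exact asymptotics for all $q\ge1$.

\subsection{Definitions of the random-cluster model and of the Brownian ensembles}

\subsubsection{The random-cluster model}
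On a finite subgraph of $\Z^2$, the random-cluster measure gives a configuration $\omega$ a weight $(p/(1-p))^{o(\omega)}q^{k(\omega)}$. Here $o(\omega)$ counts open edges and $k(\omega)$ counts clusters, after the identifications made by the boundary condition. We fix $q\ge1$ and $0<p<p_c(q)$, and write $\phi=\phi_p$ for the unique infinite-volume measure. The cluster of a vertex $u$, seen as a graph, is $\cC_u$. By \cite{CIV} there are $\tau,\kappa,\sigma>0$ such that, for $z=O(\sqrt n)$,
\begin{equation}\label{eq:OZ1}
\phi[0\lra(n,z)]\sim\kappa e^{-\tau n}g_n(z),\qquad g_t(z):=\frac{e^{-z^2/(2\sigma^2t)}}{\sqrt{2\pi\sigma^2t}}.
\end{equation}

\subsubsection{Non-intersecting Brownian bridges}
Let $W=\{x\in\R^r:x_1<\dots<x_r\}$ and $\Delta(x)=\prod_{i<j}(x_j-x_i)$. For $x,y\in W$ put
\[
D_t(x,y)=\det\big[g_t(x_i-y_j)\big]_{i,j\le r},\qquad K_t(x,y)=\frac{D_t(x,y)}{\Delta(x)\Delta(y)}.
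\]
By the Karlin--McGregor formula \cite{KM}, $D_t$ is the transition density of $r$ Brownian motions of variance $\sigma^2$ killed on leaving $W$. We write $B^{x,y}$ for $r$ bridges of variance $\sigma^2$ from $x$ to $y$ on $[0,n]$, conditioned to stay in $W$. The definitions of $K_t$ and $B^{x,y}$ extend by continuity to $\overline W$, and $B^{0,0}$ is the Brownian watermelon. Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble. After Brownian scaling, \cite[Theorem 3.1]{CH} says that, as $r\to\infty$,
\begin{equation}\label{eq:CH}
\Big(\frac{2r^{1/6}}{\sigma\sqrt n}\Big(B^{0,0}_{r+1-i}\big(\tfrac n2(1+tr^{-1/3})\big)-\sigma\sqrt{rn}\Big)\Big)_{i\ge1,\,t\in\R}\ \Longrightarrow\ \big(\mathcal A_i(t)-t^2\big)_{i\ge1,\,t\in\R}
\end{equation}
for the topology of uniform convergence on compact sets.

\smallskip\noindent\textbf{Notation and conventions.}
A vertex $z$ has coordinates $(\col z,\hgt z)$, called its column and its height. We write $|\cdot|$ for the sup norm, $\|\cdot\|$ for the Euclidean norm, and $\Lambda(z,d)$ for the box of radius $d$ around $z$. The constants $c,C>0$, and those in $O(\cdot)$, depend only on $p$ and $q$. A \emph{tuple} is an element of $\Z^r$ with distinct entries. Its increasing rearrangement is $x^\uparrow$, and $\pi x=(x_{\pi(1)},\dots,x_{\pi(r)})$ for $\pi\in\mathfrak S_r$.

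\subsection{Exposition of the results}

\begin{definition}
Given tuples $x,y$, put $a_i=(0,x_i)$, $b_i=(n,y_i)$ and $\cC_i=\cC_{a_i}$. Let $\con$ be the event that $a_i\lra b_i$ for every $i$, and $\NI$ the event that $\cC_1,\dots,\cC_r$ are distinct.
\end{definition}

\begin{theorem}\label{thm:main}
Let $q\ge1$ and $0<p<p_c(q)$. There is a function $H\ge0$, defined on tuples of every length, such that as $n\to\infty$,
\begin{equation}\label{eq:main}
\phi[\con,\NI]=\big(1+O(n^{-1/100})\big)\,\kappa^re^{-r\tau n}\,D_n(x,y)\sum_{\pi\in\mathfrak S_r}H(\pi x)H(\pi y),
\end{equation}
uniformly in $r\le n^{0.001}$ and in $x,y\in W\cap\Z^r$ with $|x-y|\le n^{0.501}$. Moreover, for each fixed $r\ge2$:
\begin{enumerate}
\item[(i)] $H$ is bounded, and it is bounded away from $0$ on $W\cap\Z^r$;
\item[(ii)] $H(x)-\mathbf 1_{x\in W}\to0$ as $\min_{i\ne j}|x_i-x_j|\to\infty$;
\item[(iii)] $H(x_2,\dots,x_r,x_1)>0$ for every $x\in W\cap\Z^r$.
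\end{enumerate}
\end{theorem}

\begin{remark}
There is no restriction on the spacings of $x$. If $r$ is fixed and $|x|,|y|=o(\sqrt n)$, which is the setting of \cite{DAl}, then by Lemma~\ref{lem:K} the formula becomes
\[
\phi[\con,\NI]\sim\frac{\kappa^r\,\Delta(x)\Delta(y)}{(2\pi)^{r/2}\sigma^{r^2}\prod_{j<r}j!}\Big(\sum_{\pi\in\mathfrak S_r}H(\pi x)H(\pi y)\Big)\,n^{-r^2/2}e^{-r\tau n}.
\]
The permutations appear because a cluster can wind around the starting points of the others. By (ii) and (iii), the vectors $(H(\pi x))_\pi$ are not all proportional. So for $r\ge2$ the exact prefactor does not have the product form $V(x)V(y)$ of the bounds in \cite{DAl}.
\end{remark}

On $\con$, let $\Gamma_i^+(t)$ and $\Gamma_i^-(t)$ be the largest and smallest heights of $\cC_i$ in column $t$, interpolated linearly on $[0,n]$.

\begin{theorem}\label{thm:coupling}
In the range of Theorem~\ref{thm:main}, let $\pi$ be a random permutation with law proportional to $H(\pi x)H(\pi y)$, independent of $B^{x,y}$. One can couple $\phi[\,\cdot\mid\con,\NI]$ with $(\pi,B^{x,y})$ so that, with probability $1-O(n^{-1/100})$,
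\[
\max_{i\le r}\ \sup_{0\le t\le n}\big|\Gamma^\pm_{\pi(i)}(t)-B^{x,y}_i(t)\big|\le n^{0.47}.
\]
\end{theorem}

For fixed $r,x,y$ this gives back the watermelon limit of \cite{DAl}. By (iii), the clusters have to be relabelled from bottom to top in that limit.

\begin{corollary}\label{cor:airy}
Let $r=r(n)\to\infty$ with $r\le n^{0.001}$, and let $x,y\in W\cap\Z^r$ satisfy $|x|,|y|\le n^{0.41}$. Let $\Gamma_{(i)}(t)$ be the $i$-th largest of $\Gamma_1^+(t),\dots,\Gamma_r^+(t)$. Under $\phi[\,\cdot\mid\con,\NI]$,
\[
\Big(\frac{2r^{1/6}}{\sigma\sqrt n}\Big(\Gamma_{(i)}\big(\tfrac n2(1+tr^{-1/3})\big)-\sigma\sqrt{rn}\Big)\Big)_{i\ge1,\,t\in\R}\ \Longrightarrow\ \big(\mathcal A_i(t)-t^2\big)_{i\ge1,\,t\in\R}.
\]
\end{corollary}

\begin{theorem}\label{thm:finite}
Let $q\ge1$, let $p^*\in(p_c(q),1)$, and let $\tau$ be the inverse correlation length at the dual parameter $p$. There is $\psi\in(0,\infty)$ such that
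\[
\phi_{p^*}\big[0\lra(n,0),\ \cC_0\text{ is finite}\big]=\big(1+O(n^{-1/100})\big)\,\frac{\psi}{n^2}\,e^{-2\tau n}.
\]
\end{theorem}

\begin{remark}
The numerical exponents in the ranges and errors are chosen for ease of checking, and we do not determine the optimal range of $r$. As in \cite{DAl,CIL}, we treat only the direction of a coordinate axis, and $p$ is fixed.
\end{remark}

\subsection{Background on the random-cluster model}

We use the FKG inequality, the spatial Markov property, finite energy and duality \cite{Gri}. We also use exponential decay in the following form \cite{BD,DRT}: under the wired measure on $\Lambda(0,d)$, the origin is connected to the boundary with probability at most $Ce^{-cd}$. By FKG, reflection and subadditivity,
\begin{equation}\label{eq:tau}
\phi[u\lra v]\le e^{-\tau|\col v-\col u|}.
\end{equation}

For a finite set $O$ of vertices, let $\Theta(O)$ be the probability that all edges touching $O$ are closed. Let $\phi_O$ be $\phi$ conditioned on this event; it is the free measure on $\Z^2\setminus O$. It satisfies FKG and decreases stochastically with $O$. Also $\Theta(O\cup O')\ge\Theta(O)\Theta(O')$, and $\Theta(O)\ge e^{-C\#O}$.

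For a finite set $F$ of edges, put $\wt(F)=(p/(1-p))^{\#F}q^{-\operatorname{rk}F}$, where $\operatorname{rk}F$ is the number of edges in a spanning forest of $F$. Let $C_1,\dots,C_r$ be disjoint finite connected graphs avoiding $O$, with total vertex set $V$. Closing their edges shows that
\begin{equation}\label{eq:weight}
\phi_O[C_1,\dots,C_r\text{ are clusters}]=\frac{\Theta(O\cup V)}{\Theta(O)}\prod_i\wt(C_i).
\end{equation}

\begin{lemma}[Locality]\label{lem:loc}
If $z\notin O$, and $O$ and $O'$ agree in $\Lambda(z,d)$, then
\[
\phi_O[z\text{ is isolated}]=(1+O(e^{-cd}))\,\phi_{O'}[z\text{ is isolated}].
\]
\end{lemma}

\begin{proof}
Let $\alpha$ be the probability that $z$ is isolated under the free measure on $\Lambda(z,d)\setminus O$. By monotonicity, $\phi_O[z\text{ is isolated}]\le\alpha$. Now condition on the set of vertices connected to $\Lambda(z,d)^c$. With probability $1-O(e^{-cd})$ it does not contain $z$. The rest of the configuration then has the free law on a subset of $\Lambda(z,d)\setminus O$, so $z$ is isolated with probability at least $\alpha$. Finally, $\alpha$ is the same for $O$ and $O'$.
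\end{proof}

\subsection{Outline of the proof}

Distinct clusters can be compared with independent ones in both directions (Lemma~\ref{lem:sandwich}). They are at least as likely as independent clusters that do not meet. They are at most as likely as independent clusters that contain disjoint connections. When the endpoints are far apart, these two events correspond to Brownian bridges staying in a slightly smaller and in a slightly larger Weyl chamber. The two probabilities then agree to first order, so no separate estimate of repulsion in the bulk is needed.

For general endpoints, we explore the clusters from both ends until they are far apart. This happens quickly, outside an event of stretched-exponentially small probability. The explored regions act as obstacles, whose effect factorises between the two ends. This gives \eqref{eq:main} with amplitudes that depend on the scale of the exploration, and comparing two scales shows that the amplitudes converge.

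Several of these ideas have precedents. The first comparison is in \cite{DAl}. The second is a pathwise form of the conditioning used there for rough upper bounds, and is close to the monotone couplings of \cite{IOVW}. Waiting until the gaps are large, and then comparing with Brownian motion in shifted chambers, is the method of Denisov and Wachtel \cite{DW}; see also \cite{DFW}. Explorations in half-planes are used by D'Alimonte and Manolescu \cite{DM}. We do not rely on the results of \cite{DAl}, nor on limit theorems for ordered walks.

\subsection{Organization of the paper}
Section~\ref{sec:one} concerns one cluster among obstacles. Section~\ref{sec:product} compares distinct clusters with independent ones. Section~\ref{sec:true} proves Theorems~\ref{thm:main} and~\ref{thm:coupling} and Corollary~\ref{cor:airy}, and Section~\ref{sec:finite} proves Theorem~\ref{thm:finite}. The estimates on walks and bridges are postponed to Section~\ref{sec:walks}, which uses no percolation.

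\section{Ornstein--Zernike theory for one cluster among obstacles}\label{sec:one}

From now on $N$ is a large integer, $N\le n\le2N$ and $r\le N^{0.001}$. We use the scales
\[
\ell=\lfloor N^{0.004}\rfloor,\qquad\eta=N^{0.36},\qquad L=N^{0.38},\qquad m=N^{0.7}.
\]
A quantity is \emph{negligible} if it is $O(e^{-c\ell})$. It remains negligible after multiplication by $e^{Cr^2\log N}$. Distances between measures are in total variation.

\subsection{The renewal representation}

Let $\cY=\{z:|\hgt z|\le\col z\}$. A \emph{piece} is a finite connected graph containing $0$, with a marked vertex $X$ called its displacement. It is a left piece if it lies in $X-\cY$, a right piece if it lies in $\cY$, and a diamond piece if both hold and $X\ne0$. Pieces are concatenated by placing the origin of each at the marked vertex of the previous one.

\begin{theorem}[\cite{CIV,OV}; see {\cite[Theorem 2.1]{IOVW}}]\label{thm:OZ}
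There are $\delta>0$, finite measures $\rho_L,\rho_R$ on left and right pieces, and a probability measure $\mathbf p$ on diamond pieces, with the following properties. Under each of them $|X|$ has exponential tails. If $|\hgt y|\le\delta\col y$, the measure $e^{\tau\col y}\phi[\cC_0\in\cdot\,,0\lra y]$ is within $Ce^{-c|y|}$ of the image under concatenation of
\[
\sum_{k\ge0}\rho_L\otimes\mathbf p^{\otimes k}\otimes\rho_R,\quad\text{restricted to sequences of total displacement }y.
\]
The support of $X$ under $\mathbf p$ generates $\Z^2$.
\end{theorem}

The last sentence is not part of the statement in \cite{IOVW}; it is justified in the Appendix.

The junctions between pieces are called \emph{renewals}. They form a random walk, with Green function $G(t,z)$. By symmetry of $\phi$, $\hgt X$ is centred under $\mathbf p$. Put $\bar\theta=\mathbf p[\col X]$. Comparing Lemma~\ref{lem:llt} with \eqref{eq:OZ1} gives $\sigma^2=\mathbf p[(\hgt X)^2]/\bar\theta$ and $\kappa=|\rho_L||\rho_R|/\bar\theta$, where $|\rho|$ denotes total mass.

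Let $\PP^\infty$ be the law of the infinite concatenation of a left piece with law $\rho_L/|\rho_L|$ and of independent pieces with law $\mathbf p$. We record two consequences of Theorem~\ref{thm:OZ}.
\begin{itemize}
\item Forgetting the constraint on the endpoint shows the following. On the part of the cluster in columns at most $\frac12\col y$, the measure $e^{\tau\col y}\phi[\,\cdot\,,0\lra y]$ is bounded by $C\PP^\infty$, up to an error $Ce^{-c|y|}$.
\item By Lemma~\ref{lem:llt}, $\PP^\infty$ describes the part of the cluster in any fixed half-plane $\{\col\le k\}$ under $\phi[\,\cdot\mid0\lra(t,0)]$ as $t\to\infty$. By reflection symmetry, the analogous law built from $\rho_R$ is therefore the mirror image of $\PP^\infty$.
\end{itemize}

\subsection{Regular clusters}

Let $n/2\le\col v-\col u\le2n$ and $|\hgt u-\hgt v|\le3n^{0.501}$. For finite $O$, define
\[
\mu_O^{u,v}=e^{\tau(\col v-\col u)}\phi_O[\cC_u\in\cdot\,,u\lra v].
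\]
By \eqref{eq:tau}, its mass is at most $1$. Given a cluster, let $V^-$ be its set of vertices in columns at most $\col u+2\ell$, and $V^+$ its set of vertices in columns at least $\col v-2\ell$. The cluster is \emph{regular} if $V^-\subset\Lambda(u,3\ell)$, $V^+\subset\Lambda(v,3\ell)$, and its diameter is at most $C_0n$. Here $C_0$ is a large constant.

\begin{lemma}\label{lem:reg}
Irregular clusters have negligible $\mu_O^{u,v}$-mass.
\end{lemma}

\begin{proof}
Being irregular and containing $v$ is an increasing event, so we may take $O=\emptyset$. The bound on the diameter follows from exponential decay. If it holds and the cluster reaches a column less than $\col u-\ell$, then $v$ is connected to one of $O(n^2)$ vertices in such columns. By \eqref{eq:tau} this has mass $O(n^2e^{-\tau\ell})$. Otherwise $V^-\subset\Lambda(u,3\ell)$ as soon as the left piece has $|X|\le\ell$, by the cone conditions. The right end is symmetric.
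\end{proof}

\subsection{Brownian approximation}

A \emph{frame} consists of integers $s\in[0,N^{0.8}]$ and $s'\in[n-N^{0.8},n]$, and of finite sets $O^-\subset\{\col\le s+\ell\}$ and $O^+\subset\{\col\ge s'-\ell\}$. We put $O=O^-\cup O^+$. A pair of vertices $u,v\notin O$ is \emph{admissible} if
\[
s\le\col u\le s+\ell,\qquad s'-\ell\le\col v\le s',\qquad|\hgt u-\hgt v|\le3n^{0.501}.
\]
Define
\[
f^-=\mathbf 1\{V^-\subset\Lambda(u,3\ell)\setminus O^-\}\,\frac{\Theta(V^-\cup O^-)}{\Theta(V^-)\Theta(O^-)},\qquad h^-(u)=\E^\infty[f^-],
\]
where the infinite cluster is started at $u$. The number $h^-(u)$ depends only on $O^-$, $u$ and $N$. Define $f^+$ and $h^+(v)$ from $O^+$ and $v$ by reflection. By finite energy, $f^\pm\le e^{C\ell^2}$.

Let $\WW^{u,v}$ be $g_{s'-s}(\hgt v-\hgt u)$ times the law of the Brownian bridge of variance $\sigma^2$ from $\hgt u$ to $\hgt v$ on $[s,s']$. Paths are extended by constants outside $[s,s']$. A cluster $C$ \emph{shadows} a path $w$ if
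\[
|\hgt z-w(t)|\le\eta\qquad\text{whenever }z\in C\text{ and }|t-\col z|\le\ell.
\]

\begin{proposition}\label{prop:one}
For every frame and admissible pair, there is a measure $\Q$ on pairs $(C,w)$ such that $C$ shadows $w$, with the following marginals. The first is at negligible distance from $\mu_O^{u,v}$. The second is at negligible distance from $\varrho\,\kappa h^-(u)h^+(v)\WW^{u,v}$, for a function $\varrho$ with $\sup|\varrho-1|=O(N^{-0.025})$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the obstacles.} Let $C$ be a regular cluster avoiding $O$, with vertex set $V$. List first the vertices of $V^-$, then those of $V^+$, then the others. By \eqref{eq:weight},
\[
\frac{\mu_O^{u,v}(C)}{\mu_\emptyset^{u,v}(C)}=\frac{\Theta(V\cup O)}{\Theta(V)\Theta(O)}=\prod_{z\in V}\frac{\phi_{O\cup V_{<z}}[z\text{ is isolated}]}{\phi_{V_{<z}}[z\text{ is isolated}]}.
\]
The set $V^-\cup O^-$ is at distance at least $n/2$ from $V^+\cup O^+$, and the other vertices of $V$ are at distance more than $\ell$ from $O$. By Lemma~\ref{lem:loc}, the three groups contribute $f^-$, $f^+$ and $1$, up to a factor $1+O(n^2e^{-c\ell})$. If $C$ meets $O$, then $\mu_O^{u,v}(C)=f^-f^+=0$. An irregular cluster with $f^-f^+\neq0$ has diameter more than $C_0n$, which has mass $O(e^{-cn})$. With Lemma~\ref{lem:reg}, we conclude that $\mu_O^{u,v}$ is at negligible distance from $f^-f^+\mu_\emptyset^{u,v}$.

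We now replace $\mu_\emptyset^{u,v}$ by the measure on sequences of pieces in Theorem~\ref{thm:OZ}. Since $f^-f^+\le e^{C\ell^2}$, we may discard any set of sequences of mass $O(e^{-c\ell^3})$.

\emph{Step 2: heights on a grid.} Choose integers $s=t_0<\dots<t_J=s'$ with spacings in $[m,2m]$. Let $u'$ be the first renewal to the right of column $\col u+2\ell$, and $v'$ the last one to the left of column $\col v-2\ell$. For $0<j<J$, let $\zeta_j$ be the height of the first renewal in a column at least $t_j$. Put $\zeta_0=\hgt u$ and $\zeta_J=\hgt v$. We discard the sequences for which one of the following exceeds $\ell^3$: $|u'-u|$, $|v'-v|$, or the size of the step that ends at one of these $J-1$ renewals. We also discard those with $|\zeta_{j+1}-\zeta_j|>\ell^2\sqrt m$ for some $j$. Chernoff's bound allows this.

The function $f^-$ depends on the pieces before $u'$, and $f^+$ on those after $v'$. Given $u'$ and $v'$, the pieces in between have the weight of a walk from $u'$ that hits $v'$. Fix $\zeta$, the points $u',v'$, and the $J-1$ steps above together with their columns. What remains of this weight is a product of $J$ Green functions. The arguments of the $j$-th one are within $O(\ell^3)$ of $(t_{j+1}-t_j,\zeta_{j+1}-\zeta_j)$. By Lemma~\ref{lem:llt}, it equals
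\[
\bar\theta^{-1}g_{t_{j+1}-t_j}(\zeta_{j+1}-\zeta_j)\big(1+O(\ell^6m^{-1/2})\big).
\]
A step $X$ can cross a given column in $\col X$ positions, so each of the $J-1$ steps contributes $\bar\theta+O(e^{-c\ell^3})$ when summed. The two ends contribute $|\rho_L|h^-(u)$ and $|\rho_R|h^+(v)$, up to errors $O(e^{-c\ell^3})$. Since $J\ell^6m^{-1/2}=O(N^{-0.026})$, the weight of $\zeta$ is
\begin{equation}\label{eq:grid}
\big(1+O(N^{-0.025})\big)\,\kappa h^-(u)h^+(v)\prod_{j<J}g_{t_{j+1}-t_j}(\zeta_{j+1}-\zeta_j),
\end{equation}
up to errors whose sum over $\zeta$ is negligible.

\emph{Step 3: the path.} Put $w(t_0)=\zeta_0$ and $w(t_J)=\zeta_J$. For $0<j<J$, let $w(t_j)$ be $\zeta_j$ plus an independent uniform variable on $[-\frac12,\frac12]$. Interpolate by independent Brownian bridges. By \eqref{eq:grid}, the measure of $w$ has the required density on the paths whose rounded increments are at most $\ell^2\sqrt m$. The other paths have $\WW^{u,v}$-mass $O(e^{-c\ell^4})$.

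Finally, discard the outcomes in which some piece has $|X|>\ell^3$, or in which the walk or $w$ oscillates by more than $\eta/10$ on some $[t_j,t_{j+1}]$. This is allowed because $\eta^2/m\ge\ell^5$. On the remaining outcomes with $f^-f^+\ne0$, the cluster shadows $w$.
\end{proof}

\section{Comparison with the product measure}\label{sec:product}

\subsection{Two inequalities}

\begin{lemma}\label{lem:sandwich}
Let $O$ be finite and let $u_1,\dots,u_r\notin O$ be distinct.
\begin{enumerate}
\item[(a)] For disjoint connected graphs $C_i\ni u_i$, we have $\phi_O[\cC_{u_i}=C_i\ \forall i]\ge\prod_i\phi_O[\cC_{u_i}=C_i]$.
\item[(b)] One can couple $\omega\sim\phi_O$ with independent $\omega_1,\dots,\omega_r\sim\phi_O$ so that, whenever the clusters $\cC_{u_i}(\omega)$ are distinct, $\cC_{u_i}(\omega)\subset\cC_{u_i}(\omega_i)$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:weight} and FKG. For (b), sample the clusters of $\omega$ in turn. Suppose that the first $i-1$ clusters, with total vertex set $V$, and $\omega_1,\dots,\omega_{i-1}$ have been sampled. If $u_i\in V$, sample $\omega_i$ independently. Otherwise, sample $\omega'\le\omega_i$ from a monotone coupling of $\phi_{O\cup V}$ and $\phi_O$, and let $\cC_{u_i}(\omega)=\cC_{u_i}(\omega')$. By the Markov property, this cluster has the correct conditional law. In both cases $\omega_i$ has conditional law $\phi_O$, so it is independent of the past.
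\end{proof}

To keep track of the order of the clusters, consider the open paths started at $a_i$ and stopped at their first visit to column $\lfloor n/2\rfloor$. Let $\xi_i$ be the largest height of their endpoints. On $\con\cap\NI$ the $\xi_i$ are distinct. We put
\[
\ord=\{\xi_1<\dots<\xi_r\},\qquad\mathsf E(x,y)=\con\cap\NI\cap\ord.
\]
Thus $\con\cap\NI$ is the disjoint union of the events $\mathsf E(\pi x,\pi y)$, $\pi\in\mathfrak S_r$. We define $\mathsf E(u,v)$ in the same way for general endpoints $u_i,v_i$.

\subsection{A rough lower bound}

\begin{lemma}\label{lem:lower}
Let $n$ be large, $r\le n^{0.001}$, $x,y\in W\cap\Z^r$ and $|x-y|\le n^{0.501}$. With probability at least $\exp(-r\tau n-n^{0.0032})$, the event $\mathsf E(x,y)$ occurs and each $\cC_i$ meets $\{\col\le0\}\cup\{\col\ge n\}$ only at $a_i$ and $b_i$.
\end{lemma}

\begin{proof}
Let $\log^5n\le t\le n$ and $|z|\le\sqrt t$. Let $\mathcal M$ be the set of diamond pieces with displacement $(t,z)$ whose heights are at most $\sqrt t\log n$ in absolute value. We claim that
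\begin{equation}\label{eq:block}
\phi[\cC_0\in\mathcal M]\ge n^{-1}e^{-\tau t}.
\end{equation}
By Lemma~\ref{lem:llt} and Chernoff's bound, the sequences of $\mathbf p$-pieces whose concatenation lies in $\mathcal M$ have total weight at least $G(t,z)-Ce^{-c\log^2n}\ge ct^{-1/2}$. Fix a left piece $\gamma_L$ and a right piece $\gamma_R$ of positive weight. By Theorem~\ref{thm:OZ}, the cluster $\cC_0$ is the concatenation of $\gamma_L$, an element of $\mathcal M$ and $\gamma_R$ with probability at least $ct^{-1/2}e^{-\tau t}$. By \eqref{eq:weight}, deleting $\gamma_L$ and $\gamma_R$ costs at most a constant factor. This proves \eqref{eq:block}.

Put $d(t)=\min(t,n-t)$ and $t_0=\lceil n^{0.002}\log^9n\rceil$. Choose integers $t_0<\dots<t_J=n-t_0$ such that $\lambda_j=t_{j+1}-t_j$ lies between one and four times $d(t_j)n^{-0.002}\log^{-4}n$. Then $J\le Cn^{0.002}\log^5n$. Let
\[
\psi_i(t)=x_i+(y_i-x_i)t/n+i\sqrt{d(t)}.
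\]
On $[t_j,t_{j+1}]$, this function varies by at most $2n^{0.001}\lambda_j/\sqrt{d(t_j)}=o(\sqrt{\lambda_j})$. So we may join the points $(t_j,\lfloor\psi_i(t_j)\rfloor)$ by pieces as in \eqref{eq:block}. Pieces with different $i$ are disjoint and ordered, since $\psi_{i+1}-\psi_i\ge\sqrt d$ and $\sqrt{\lambda_j}\log n=o(\sqrt{d(t_j)})$.

Join $a_i$ to $(t_0,\lfloor\psi_i(t_0)\rfloor)$ by going right to column $r+1-i$, then up, then right. These paths are disjoint and have length at most $3t_0$. Do the same at the right end.

The weight $\wt$ is multiplicative under concatenation, and $\Theta$ is supermultiplicative. By \eqref{eq:weight}, the probability that the resulting graphs are clusters is at least the product of the corresponding probabilities for their pieces and paths. Summing over the pieces gives at least $\exp(-r\tau n-rJ\log n-Crt_0)$, which is enough.
\end{proof}

\subsection{Well-separated endpoints}

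Fix a frame and admissible pairs $(u_i,v_i)$, $i\le r$. Let $\hat u,\hat v\in\Z^r$ be the vectors of heights. Assume that the entries of $\hat u$ differ pairwise by at least $L$, and likewise for $\hat v$. Put $\Xi=\exp(\tau\sum_i(\col v_i-\col u_i))$ and
\[
M=\kappa^rD_{s'-s}(\hat u,\hat v)\prod_ih^-(u_i)h^+(v_i)\quad\text{if }\hat u,\hat v\in W,\qquad M=0\quad\text{otherwise}.
\]

\begin{proposition}\label{prop:glue}
We have
\[
\Xi\,\phi_O[\mathsf E(u,v)]=(1+O(N^{-0.01}))M+O(e^{-c\ell}).
\]
Moreover, if $\hat u,\hat v\in W$, there is a measure on families $(C_i,w_i)_{i\le r}$ such that $C_i$ shadows $w_i$, whose marginals are within $O(N^{-0.01}M+e^{-c\ell})$ of the following two measures. The first is the measure of $(\cC_{u_i})_i$ under $\Xi\,\phi_O[\,\cdot\cap\mathsf E(u,v)]$. The second is $M$ times the law of non-intersecting bridges from $\hat u$ to $\hat v$ on $[s,s']$.
\end{proposition}

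\begin{proof}
Let $\Q$ be the product of the $r$ measures given by Proposition~\ref{prop:one}. Up to negligible errors, its first marginal is $\bigotimes_i\mu_O^{u_i,v_i}$, and its second marginal has density $1+O(N^{-0.02})$ with respect to $\bigotimes_i\kappa h^-(u_i)h^+(v_i)\WW^{u_i,v_i}$. Let $\iota=(1,2,\dots,r)$, and let $F_\pm$ be the event that $w(t)\pm3\eta\iota\in W$ for all $t$.

\emph{Lower bound.} On $F_-$ the $C_i$ are disjoint, and ordered in every column. By Lemma~\ref{lem:sandwich}(a), the measure of the clusters under $\Xi\,\phi_O[\,\cdot\cap\mathsf E(u,v)]$ dominates the first marginal of $\mathbf 1_{F_-}\Q$, up to a negligible error.

\emph{Upper bound.} By Lemma~\ref{lem:sandwich}(b), and up to a negligible error, $\Xi\,\phi_O[\mathsf E(u,v)]$ is at most the $\Q$-mass of the following event: there are disjoint connected subgraphs $C_i'\subset C_i$, containing $u_i$ and $v_i$, that satisfy $\ord$. Assume that this event occurs.

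Disjoint paths crossing a vertical strip have the same order on its two sides. In column $s+\ell$, the graph $C_i$ lies within $\eta$ of height $\hat u_i$, and $L>2\eta$. Considering the strip between columns $s+\ell$ and $\lfloor n/2\rfloor$, we see that $\ord$ forces $\hat u\in W$.

Next, suppose that $w_i(t)>w_{i+1}(t)+2\eta$ for some $t\in[s,s']$. Choose an integer $t'\in[s+\ell,s'-\ell]$ within $\ell$ of $t$. Then $C_i$ lies strictly above $C_{i+1}$ in column $t'$, and strictly below it in column $s+\ell$. This is impossible, since $C_i'$ and $C_{i+1}'$ contain disjoint crossings between these columns. Hence $F_+$ occurs, and in particular $\hat v\in W$. This proves the proposition when $\hat u$ or $\hat v$ is not in $W$.

\emph{The bounds match.} Let $\hat u,\hat v\in W$. By the Karlin--McGregor formula,
\[
\Big(\bigotimes_i\WW^{u_i,v_i}\Big)[F_\pm]=D_{s'-s}(\hat u\pm3\eta\iota,\hat v\pm3\eta\iota).
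\]
Since $\hat u_j-\hat u_i\ge(j-i)L$, we have
\[
\Delta(\hat u\pm3\eta\iota)/\Delta(\hat u)=1+O(r^2\eta/L)=1+O(N^{-0.018}),
\]
and likewise for $\hat v$. By \eqref{eq:Kstable}, the shift changes $K_{s'-s}$ by a factor $1+O(N^{-0.05})$. So both $\Q[F_+]$ and $\Q[F_-]$ equal $(1+O(N^{-0.01}))M+O(e^{-c\ell})$, which gives the first claim.

For the second, take $\mathbf 1_{F_-}\Q$. Up to the errors above, each of its marginals is dominated by the target measure and has the same mass.
\end{proof}

\section{Asymptotics for the random-cluster measure}\label{sec:true}

\subsection{Edge repulsion}

Put $s_k=k\lfloor N^{0.78}\rfloor$. An integer $s$ is a \emph{bridge level} of a graph if exactly one of its edges joins columns $s-1$ and $s$. In this subsection we allow any points $a_i$ in columns $[-\ell,0]$ and $b_i$ in columns $[n,n+\ell]$ with $|\hgt a_i-\hgt b_i|\le n^{0.501}$. Let
\[
R_i=[-N^{0.8},N^{0.8}]\times[\hgt a_i-N^{0.41},\hgt a_i+N^{0.41}].
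\]
Connected graphs $C_i\ni a_i,b_i$ are \emph{spread on the left} if the following hold.
\begin{enumerate}
\item[(S1)] Each $C_i$ has a bridge level among any $\ell$ consecutive integers of $[1,N^{0.8}]$.
\item[(S2)] The part of $C_i$ in columns at most $N^{0.8}$ lies in $R_i$.
\item[(S3)] For some $1\le k\le\ell$, any two vertices in columns $[s_k,s_k+\ell]$ that belong to different $C_i$ have heights differing by at least $L$. If $r=2$, we also require $s_k$ to be a bridge level of both graphs.
\end{enumerate}
They are \emph{spread} if this and its mirror image under $\col\mapsto n-\col$ both hold.

\begin{lemma}\label{lem:edge}
The probability that the clusters $\cC_{a_i}$ are distinct, contain the respective $b_i$, and are not spread is $O(e^{-r\tau n-c\ell})$.
\end{lemma}

\begin{proof}
Being spread passes to connected subgraphs containing $a_i$ and $b_i$. By Lemma~\ref{lem:sandwich}(b), it suffices to show that failure has negligible mass under $\bigotimes_i\mu_\emptyset^{a_i,b_i}$. By Lemma~\ref{lem:reg} we may assume that the clusters are regular. We treat the left end. At the cost of a factor $C^r$, we may use $r$ independent samples of $\PP^\infty$ started at the $a_i$.

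Outside a negligible event, all pieces starting in columns at most $n$ have $|X|\le\ell/2$, and up to column $2N^{0.8}$ the walks stay within $N^{0.41}/2$ of their initial heights. A renewal in a positive column gives a bridge level. So (S1) and (S2) hold.

Let $Y_{i,k}$ be the first renewal of the $i$-th walk in a column at least $s_k$. Condition on the walks up to the points $Y_{i,k-1}$, and suppose that these lie in columns at most $s_{k-1}+\ell$. Sum over the step that ends at $Y_{i,k}$ and use $G(t,z)\le Ct^{-1/2}$. This shows that $\hgt Y_{i,k}$ takes any given value with probability $O(N^{-0.39})$. So two of these heights are within $2L$ of each other with probability $O(r^2LN^{-0.39})=o(1)$. When $r=2$, both $Y_{i,k}$ lie in column $s_k$ with probability at least $c$, by the renewal theorem.

By the cone condition, in columns $[s_k,s_k+\ell]$ the heights of $C_i$ are within $\ell$ of $\hgt Y_{i,k}$. Hence each $k$ realises (S3) with conditional probability at least $c$, and all $\ell$ of them fail with negligible probability.
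\end{proof}

\subsection{Exploration and amplitudes}\label{sec:explore}

We return to $a_i=(0,x_i)$ and $b_i=(n,y_i)$, where $x,y$ are tuples, not necessarily increasing, with $|x-y|\le n^{0.501}$.

For $s\ge1$, let $A_i(s)$ be the set of vertices joined to $a_i$ by an open path in $\{\col<s\}$. Call $s$ a \emph{break level} for $i$ if exactly one open edge leaves $A_i(s)$. The outer endpoint of this edge lies in column $s$ and is called the \emph{tip}. For $1\le k\le\ell$, \emph{attempt $k$ succeeds} if the following hold.
\begin{itemize}
\item Every $i$ has a break level in $[s_k,s_k+\ell]$. Write $A_i$ and $u_i$ for the set and the tip at the first one.
\item The sets $A_i\cup\{u_i\}$ are disjoint and lie in the respective $R_i$.
\item The heights of the tips differ pairwise by at least $L$.
\end{itemize}
The \emph{left datum} $\bA$ is the outcome of the first successful attempt. It consists of $s=s_k$, the set $O^-=\bigcup_iA_i$, the tips, and the open edges touching $O^-$. We write $\wt(\bA)$ for the weight of these edges. The outcomes of attempts $1,\dots,k$ can be read from the edges touching $O^-$. So the datum equals $\bA$ exactly when these edges have the prescribed states.

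The right datum $\bB$, with $s'$, $O^+$ and tips $v_i$, is defined from the $b_i$ by reflection. Put
\[
\varpi(\bA)=\wt(\bA)\,\Theta(O^-)\,e^{\tau\sum_i\col u_i},
\]
and define $\varpi(\bB)$ by reflection.

\begin{lemma}\label{lem:mass}
We have $\sum_\bA\varpi(\bA)\le N^{Cr}$.
\end{lemma}

\begin{proof}
Fix the tips, in one of at most $N^{2r}$ ways. By finite energy, $\Theta(O^-)\le C^r\Theta(O^-\cup\{u_1,\dots,u_r\})$. By \eqref{eq:weight}, $\wt(\bA)\Theta(O^-\cup\{u_1,\dots,u_r\})$ is the probability that the clusters of the $a_i$ are exactly the $r$ components of $\bA$. These events are disjoint, and each implies that $a_i\lra u_i$ in distinct clusters. By Lemma~\ref{lem:sandwich}(b) and \eqref{eq:tau}, their total probability is at most $e^{-\tau\sum_i\col u_i}$.
\end{proof}

Define the amplitude at scale $N$ by
\[
H_N(x)=\frac1{\Delta(x^\uparrow)}\sum_{\bA:\ \hat u\in W}\varpi(\bA)\,\Delta(\hat u)\prod_ih^-(u_i).
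\]
It does not depend on $n$ or $y$.

\begin{proposition}\label{prop:scale}
We have
\begin{equation}\label{eq:scale}
e^{r\tau n}\phi[\mathsf E(x,y)]=(1+O(N^{-0.01}))\,\kappa^rH_N(x)H_N(y)D_n(x^\uparrow,y^\uparrow)+O(e^{-c\ell}).
\end{equation}
\end{proposition}

\begin{proof}
On $\con$, a bridge level of $\cC_i$ in $[1,n]$ is a break level for $i$. So if $\con\cap\NI$ occurs and the clusters are spread, both explorations succeed. By Lemma~\ref{lem:edge}, we may restrict to the event that they do.

The two data form a frame, and the pairs $(u_i,v_i)$ are admissible. Each explored set is attached to the rest of the plane by a single open edge. Hence the data have probability $\wt(\bA)\wt(\bB)\Theta(O)$, and given them the edges not touching $O$ have law $\phi_O$. Moreover, $\mathsf E(x,y)$ occurs if and only if $\mathsf E(u,v)$ occurs in these remaining edges. By Lemma~\ref{lem:loc},
\begin{equation}\label{eq:factor}
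\Theta(O)=(1+O(e^{-cn}))\,\Theta(O^-)\Theta(O^+).
\end{equation}
Therefore
\begin{equation}\label{eq:sum}
e^{r\tau n}\phi[\mathsf E(x,y)]=(1+O(e^{-cn}))\sum_{\bA,\bB}\varpi(\bA)\varpi(\bB)\,\Xi\,\phi_O[\mathsf E(u,v)]+O(e^{-c\ell}).
\end{equation}
Apply Proposition~\ref{prop:glue} to each term. The additive errors have a negligible sum, by Lemma~\ref{lem:mass}. Sorting does not increase sup-norm distances, so $|\hat u-x^\uparrow|,|\hat v-y^\uparrow|\le N^{0.41}$ when $\hat u,\hat v\in W$. By \eqref{eq:Kstable},
\[
D_{s'-s}(\hat u,\hat v)=(1+O(N^{-0.05}))\,\Delta(\hat u)\Delta(\hat v)K_n(x^\uparrow,y^\uparrow).
\]
The sum now factorises, which gives \eqref{eq:scale}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:coupling} and of Corollary~\ref{cor:airy}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $y=x$ in \eqref{eq:scale}. By Lemma~\ref{lem:K}, $\kappa^rD_n(x^\uparrow,x^\uparrow)\ge e^{-Cr^2\log N}$. The left side is at most $1$, by Lemma~\ref{lem:sandwich}(b) and \eqref{eq:tau}. So $H_N(x)\le e^{Cr^2\log N}$.

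Let $N\le N'\le2N$ and $n=N'$. The left side of \eqref{eq:scale} does not depend on the scale, so using both scales gives
\[
|H_{N'}(x)^2-H_N(x)^2|\le CN^{-0.01}H_N(x)^2+Ce^{-c\ell}.
\]
These errors are summable along $N,2N,4N,\dots$. Hence $H(x)=\lim_NH_N(x)$ exists, and
\[
|H(x)-H_N(x)|\le CN^{-0.01}H_N(x)+Ce^{-c\ell},
\]
uniformly in $x$ and in $r\le N^{0.001}$. Taking $N=n$, we obtain for all tuples with $|x-y|\le n^{0.501}$ that
\begin{equation}\label{eq:ordered}
e^{r\tau n}\phi[\mathsf E(x,y)]=(1+O(n^{-0.01}))\,\kappa^rH(x)H(y)D_n(x^\uparrow,y^\uparrow)+O(e^{-cn^{0.004}}).
\end{equation}
Sum this over the $r!$ pairs $(\pi x,\pi y)$. By Lemma~\ref{lem:lower} the sum of the left sides is at least $e^{-n^{0.0032}}$, so the additive error is absorbed in the relative one. This proves \eqref{eq:main}.

For (i), use \eqref{eq:ordered} with $y=x$ and one large $n$ depending on $r$. The determinant is bounded above and below uniformly in $x$. The left side is at most $1$, and it is at least $e^{-n^{0.0032}}$ if $x\in W$.

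For (ii), let $n=N$ be the largest integer with $L\le\min_{i\ne j}|x_i-x_j|$. Apply Proposition~\ref{prop:glue} with $O=\emptyset$, $s=0$, $s'=n$, $u_i=(0,x_i)$ and $v_i=(n,x_i)$. Here $h^\pm=\PP^\infty[V^-\subset\Lambda(0,3\ell)]\to1$. Comparing with \eqref{eq:ordered} gives $H(x)^2-\mathbf 1_{x\in W}\to0$.

For (iii), apply Lemma~\ref{lem:lower} with both tuples equal to $(x_2,\dots,x_r,x_r+1)$. Attach $(0,x_1)$ to the top cluster by a path through column $-1$, and attach $(n,x_1)$ through column $n+1$. By finite energy, this costs a factor independent of $n$. So for $x'=(x_2,\dots,x_r,x_1)$, the left side of \eqref{eq:ordered} at $(x',x')$ is at least a constant times $e^{-n^{0.0032}}$. This forces $H(x')>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Take $N=n$, and decompose $\con\cap\NI$ according to $\pi$ and to the two data, as in \eqref{eq:sum}. In each term use the second part of Proposition~\ref{prop:glue}. By Lemmas~\ref{lem:mass} and~\ref{lem:lower}, the errors add up to a fraction $O(n^{-0.01})$ of the total mass.

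So, outside an event of probability $O(n^{-0.01})$, we may assume the following. The permutation has the stated law, by \eqref{eq:ordered}. Given the permutation and the data, the unexplored part of $\cC_{\pi(i)}$ shadows $w_i$, where $w$ is a system of non-intersecting bridges from $\hat u$ to $\hat v$ on $[s,s']$. Also $|\hat u-x|,|\hat v-y|\le n^{0.41}$.

Conditionally on the permutation and the data, Lemma~\ref{lem:bridges} couples $w$ with $B^{x,y}$. With probability $1-O(n^{-0.01})$, they agree on $[n^{0.9},n-n^{0.9}]$, and both stay within $n^{0.46}$ of $x$ before this interval and of $y$ after it. The left explored part of $\cC_{\pi(i)}$ has heights within $2n^{0.41}$ of $\hat u_i$, and likewise on the right. The bound $n^{0.47}$ follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:airy}]
The error $n^{0.47}$ in Theorem~\ref{thm:coupling} is $o(\sqrt n\,r^{-1/6})$. By Lemma~\ref{lem:bridges}, we may replace $B^{x,y}$ by $B^{0,0}$ on $[n^{0.9},n-n^{0.9}]$. Now apply \eqref{eq:CH}.
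\end{proof}

\section{Finite connections in the supercritical model}\label{sec:finite}

We keep working with the subcritical measure $\phi$, and take $r=2$. Let $\mathsf F$ be the event that the faces $o^-=(\frac12,\frac12)$ and $o^+=(n-\frac12,\frac12)$ lie in the same finite dual cluster. Equivalently, some open circuit surrounds both faces, and none surrounds exactly one. By duality, Theorem~\ref{thm:finite} says that $n^2e^{2\tau n}\phi[\mathsf F]$ converges to a positive limit at rate $n^{-0.01}$.

Let $E^-$ be the set of edges $\{(-j,0),(-j,1)\}$ with $j\ge0$, and let $E^+$ be its mirror image under $\col\mapsto n-\col$. A circuit surrounds $o^\pm$ if and only if it has an odd number of edges in $E^\pm$. Put $\ell_0=\lfloor N^{0.0035}\rfloor$. Let $E_0^\pm$ consist of the edges with $j\le\ell_0$, and let $S^\pm$ be the set of their endpoints.

On $\mathsf F$, let $\mathcal D$ be the dual cluster of $o^-$. The outer boundary of the union of its faces is an open circuit $\gamma$. Let $\mathsf{Loc}$ be the event that $\mathsf F$ occurs and the cluster of $\gamma$ has no edge in $E^\pm\setminus E^\pm_0$.

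\subsection{Rough bounds}

\begin{lemma}\label{lem:Frough}
We have $\phi[\mathsf F]\ge c\,e^{-2\tau n-n^{0.0032}}$ and $\phi[\mathsf F\setminus\mathsf{Loc}]=O(e^{-2\tau n-c\ell_0})$.
\end{lemma}

\begin{proof}
For the first bound, apply Lemma~\ref{lem:lower} with $x=y=(0,1)$, and open the two edges with $j=0$. Then $\mathsf F$ occurs.

For the second, let $R$ be the bounding rectangle of $\gamma$. By exponential decay we may assume that its diameter is at most $C_0n$. Conditioning on $\mathcal D$ reveals only edges in $R$. By exponential decay in wired boxes, for $d\le n$ the cluster of $\gamma$ then reaches distance $d$ from $R$ with conditional probability at most $Cne^{-cd}$.

Fix an edge $e^-$ of $\gamma$ on the left side of $R$, and an edge $e^+$ of $\gamma$ on its right side. With conditional probability at least $\frac12$, the cluster of $\gamma$ stays within $C\log n$ of $R$. On this event, close $e^\pm$ and the next $C\log n$ vertical edges outward in the same rows. The two arcs of $\gamma$ are then in distinct clusters. Indeed, their clusters do not cross the curve formed by the two horizontal half-lines and a dual path in $\mathcal D$.

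By finite energy, Lemma~\ref{lem:sandwich}(b), \eqref{eq:tau} and a sum over $e^\pm$, the rectangle $R$ has width at least $n+k$ with probability at most $n^Ce^{-2\tau(n+k)}$. Its width is always at least $n$. If $\mathsf{Loc}$ fails, then either the width is at least $n+\ell_0/2$, or the cluster of $\gamma$ reaches distance $\ell_0/2$ from $R$. Both cases satisfy the required bound.
\end{proof}

\subsection{Reduction to two clusters}

Let $A(s)$ be the set of vertices joined to $S^-$ by an open path in $\{\col<s\}$. In this section, attempt $k$ succeeds if exactly two open edges leave $A(s_k)$, their tips are at distance at least $L$, and $A(s_k)$ and the tips lie in $[-N^{0.8},N^{0.8}]\times[-2N^{0.41},2N^{0.41}]$. The first success defines a datum $\bA$ and a weight $\varpi(\bA)$ as in Section~\ref{sec:explore}. We label its tips from bottom to top. Call the datum a \emph{cap} if its open edges satisfy:
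\begin{enumerate}
\item[(C1)] no circuit surrounds $o^-$;
\item[(C2)] the tips are joined by a path with an odd number of edges in $E^-$;
\item[(C3)] the component of the tips has no edge in $E^-\setminus E_0^-$.
\end{enumerate}
In a cap, every path between the tips has odd parity. So closing $E_0^-$ disconnects the tips, and leaves each of them connected to $S^-$. Right caps are defined by reflection.

Let $\mathsf G$ be the event that both data are caps, and that the left tips are joined to the right tips by two distinct clusters $M_1,M_2$ of the unexplored edges.

\begin{lemma}\label{lem:FG}
We have $\phi[\mathsf F]=(1+O(e^{-c\ell_0}))\phi[\mathsf G]+O(e^{-2\tau n-c\ell_0})$.
\end{lemma}

\begin{proof}
Let $\omega'$ be $\omega$ with $E_0^\pm$ closed. Let $\mathsf T$ be the event that two distinct clusters of $\omega'$ join $S^-$ to $S^+$. By the remark above, $\mathsf G\subset\mathsf T$.

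We claim that $\mathsf{Loc}\subset\mathsf T$. Take a dual open path from $o^-$ to $o^+$. Modulo $2$, the edges it crosses together with $E^-\cup E^+$ meet every circuit an even number of times. They are therefore the bichromatic edges of a two-colouring of $\Z^2$. On $\mathsf{Loc}$, an edge of the cluster of $\gamma$ is bichromatic exactly when it is in $E_0^-\cup E_0^+$. Removing these edges cuts $\gamma$ into monochromatic arcs. Between two consecutive arcs that join $S^-$ to $S^+$, the removed edges all lie in $E_0^-$ or all lie in $E_0^+$. Since $\gamma$ has an odd number of edges in $E_0^-$, two such arcs have different colours. They lie in distinct clusters of $\omega'$, which proves the claim.

Let $\mathsf T'\subset\mathsf T$ be the event that the two clusters can be chosen to be spread, for some choice of endpoints in $S^\pm$, and that all other clusters of $\omega'$ meeting $S^\pm$ have diameter at most $\ell$. Given the two clusters, the rest is dominated by $\phi$. Lemma~\ref{lem:edge} and finite energy thus give
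\begin{equation}\label{eq:T}
\phi[\mathsf T\setminus\mathsf T']\le Ce^{C\ell_0}e^{-2\tau n-c\ell}=O(e^{-2\tau n-c\ell/2}).
\end{equation}

On $\mathsf T'$ both explorations succeed, by (S2) and (S3). Each of the two clusters contains exactly one of the two exit edges on each side. So the tips are joined by two distinct unexplored clusters $M_1,M_2$. By (S1), the parts of the two clusters in columns at most $0$ or at least $n$ have been explored, so $M_1$ and $M_2$ have no edge in $E^\pm$. Let $\mathcal X$ be the union of the clusters of $\omega$ that meet $S^\pm$. A circuit in $\mathcal X$ lies in one datum, lies in one $M_i$, or uses all four exit edges.

On $\mathsf{Loc}\cap\mathsf T'$, the circuit $\gamma$ is of the last kind, which gives (C2) and (C3). Condition (C1) holds because no circuit separates $o^-$ from $o^+$. Hence $\mathsf{Loc}\cap\mathsf T'\subset\mathsf G$.

Conversely, on $\mathsf G\cap\mathsf T'$, circuits of the first two kinds surround neither face. Circuits of the last kind exist and surround both. So $\mathsf F$ occurs unless a circuit disjoint from $\mathcal X$ surrounds $o^-$ or $o^+$. Such a circuit surrounds all of $S^-$ or $S^+$. Given $\mathcal X$, which determines $\mathsf G\cap\mathsf T'$, this has probability $O(e^{-c\ell_0})$. We conclude with \eqref{eq:T} and Lemma~\ref{lem:Frough}.
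\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $\bA,\bB$ be caps, and take an unexplored configuration in which the tips are joined by two distinct clusters. Adding the open edges of the caps lowers the number of clusters by $\operatorname{rk}\bA+\operatorname{rk}\bB-1$. Hence
\[
\phi[\mathsf G]=q\sum_{\bA,\bB\text{ caps}}\wt(\bA)\wt(\bB)\Theta(O)\,\phi_O[\text{two distinct clusters join the left to the right tips}].
\]
Closing $E_0^-$ in a cap changes $\wt$ by a factor at most $e^{C\ell_0}$, is at most $2^{\ell_0+1}$-to-one, and separates the tips. The proof of Lemma~\ref{lem:mass} then gives $\sum_{\bA\text{ cap}}\varpi(\bA)\le e^{C\ell_0}$.

The event in brackets is a union of four events of the form $\mathsf E$, according to the matching and the order. Apply Proposition~\ref{prop:glue} to each; only one has $M\neq0$. By \eqref{eq:factor} and \eqref{eq:Kstable},
\[
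e^{2\tau n}\phi[\mathsf G]=(1+O(N^{-0.01}))\,q\kappa^2\Psi_N^2K_n(0,0)+O(e^{-c\ell}),
\]
where
\[
\Psi_N=\sum_{\bA\text{ cap}}\varpi(\bA)\Delta(\hat u)h^-(u_1)h^-(u_2),\qquad K_n(0,0)=\frac1{2\pi\sigma^4n^2}.
\]
Put $\alpha_n=n^2e^{2\tau n}\phi[\mathsf F]$. The lower bound in Lemma~\ref{lem:Frough} absorbs all additive errors, so Lemma~\ref{lem:FG} gives
\[
\alpha_n=(1+O(N^{-0.01}))\,\frac{q\kappa^2\Psi_N^2}{2\pi\sigma^4}\qquad\text{for }N\le n\le2N.
\]
In particular $\log\alpha_n-\log\alpha_N=O(N^{-0.01})$ in this range. Summing over dyadic scales shows that $\log\alpha_n$ converges at rate $n^{-0.01}$.
\end{proof}

\section{Local statistics of directed walks and Brownian bridges}\label{sec:walks}

\subsection{A local limit theorem}

\begin{lemma}\label{lem:llt}
Let $(\theta,\xi)\in\Z_{\ge1}\times\Z$ have exponential tails and $\E\xi=0$, and suppose that its support generates $\Z^2$. Put $\bar\theta=\E\theta$ and $\sigma^2=\E\xi^2/\bar\theta$. Let $G(t,z)$ be the probability that the walk with these steps visits $(t,z)$. Then $G(t,z)\le Ct^{-1/2}$ for all $z$, and for $|z|\le t^{0.6}$,
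\[
G(t,z)=\bar\theta^{-1}g_t(z)\big(1+O(t^{-1/2}+|z|^3t^{-2})\big).
\]
\end{lemma}

\begin{proof}
Put $\hat G_t(k)=\sum_zG(t,z)e^{kz}$ and $\Phi(w,k)=\E[w^\theta e^{k\xi}]$. Then $\sum_tw^t\hat G_t(k)=(1-\Phi(w,k))^{-1}$. Write $k=\alpha+i\beta$ with $|\beta|\le\pi$. For $\alpha=0$ and $|w|\le1$, the assumption on the support shows that $\Phi=1$ only at $(w,\beta)=(1,0)$, where $\partial_w\Phi=\bar\theta$.

We apply the implicit function theorem, compactness and the residue theorem. For $|\alpha|$ small, $\hat G_t(k)=O(e^{-ct})$ when $\beta$ is outside a small neighbourhood of $0$. Inside that neighbourhood,
\[
\hat G_t(k)=\big(\bar\theta^{-1}+O(|k|)\big)\exp\big(\tfrac12\sigma^2tk^2+O(t|k|^3)\big)+O(e^{-ct}).
\]
Insert this in $G(t,z)=\frac1{2\pi}\int_{-\pi}^\pi\hat G_t(k)e^{-kz}\,d\beta$. Taking $\alpha=0$ gives the first claim, and taking $\alpha=z/(\sigma^2t)$ gives the second.
\end{proof}

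\subsection{Stability of the Karlin--McGregor determinant}

For $x,y\in W$, let $P_t(x,y)=D_t(x,y)/\prod_ig_t(x_i-y_i)$. This is the probability that independent bridges from $x$ to $y$ do not meet.

\begin{lemma}\label{lem:K}
For all $r$, $t>0$ and $x,y\in\overline W$,
\[
\|\nabla_x\log K_t(x,y)\|\le C\,\frac{\|x-y\|+r\sqrt t}{t},\qquad|\partial_t\log K_t(x,y)|\le C\Big(\frac{r^2}t+\frac{\|x-y\|^2}{t^2}\Big).
\]
Moreover, $K_t(0,0)=(2\pi)^{-r/2}(\sigma^2t)^{-r^2/2}/\prod_{j<r}j!$. If $x,y\in W\cap\Z^r$ and $t\ge r+1$, then $P_t(x,y)\ge e^{-Cr^2\log t}$.
\end{lemma}

\begin{proof}
By scaling, take $\sigma=1$. For a unitary matrix $U$, let $Q(U)$ be the squared Hilbert--Schmidt norm of $\operatorname{diag}(x)-U\operatorname{diag}(y)U^*$. The Harish-Chandra--Itzykson--Zuber formula \cite{IZ} reads
\begin{equation}\label{eq:HCIZ}
K_t(x,y)=\frac{t^{-r^2/2}}{(2\pi)^{r/2}\prod_{j<r}j!}\int e^{-Q(U)/2t}\,dU,
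\end{equation}
where $dU$ is the Haar probability measure. This gives $K_t(0,0)$. Let $\langle\cdot\rangle$ denote the average with weight $e^{-Q/2t}$.

The probability $P_t(x,y)$ increases with the spacings of $x$ and $y$, as one sees by adding affine functions to the bridges. Since $P_t(x,y)=P_1(x/\sqrt t,y/\sqrt t)$, it decreases with $t$. By \eqref{eq:HCIZ},
\[
0\ge\partial_t\log P_t=-\frac{r(r-1)}{2t}+\frac{\langle Q\rangle-\|x-y\|^2}{2t^2}.
\]
Thus $\langle Q\rangle\le\|x-y\|^2+r^2t$, on $\overline W$ by continuity. The two derivative bounds follow, because $\|\nabla_xQ\|\le2\sqrt Q$ and $\partial_t\log K_t=-r^2/(2t)+\langle Q\rangle/(2t^2)$.

For integer points, $P_t(x,y)\ge P_t(\iota,\iota)$ with $\iota=(1,\dots,r)$. There $Q\le4r^3$ and $\Delta(\iota)=\prod_{j<r}j!$. So \eqref{eq:HCIZ} gives $P_t(\iota,\iota)\ge t^{-r(r-1)/2}e^{-2r^3/t}$.
\end{proof}

The kernel $K_t$ is symmetric in $x$ and $y$, and $\overline W$ is convex, so we can integrate these bounds along segments. Suppose that $t,t'\in[n/2,n]$, $|t-t'|\le2N^{0.8}$, $|x-y|\le3n^{0.501}$ and $|x-x'|,|y-y'|\le2N^{0.41}$. Then
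\begin{equation}\label{eq:Kstable}
K_{t'}(x',y')=(1+O(N^{-0.05}))K_t(x,y).
\end{equation}

\begin{lemma}\label{lem:bridges}
Let $r,x,y$ be as in Theorem~\ref{thm:main}. Let $B'$ be a system of non-intersecting bridges from $x'$ to $y'$ on $[s,s']$. Assume that $0\le s,n-s'\le n^{0.8}$, and that $x',y'\in\overline W$ satisfy $|x'-x|,|y'-y|\le n^{0.41}$. Put $t=n^{0.9}$. Then the laws of $B^{x,y}$ and $B'$ on $[t,n-t]$ are at distance $O(n^{-0.01})$.

Moreover, with probability $1-O(n^{-0.01})$, the system $B^{x,y}$ stays within $n^{0.46}$ of $x$ before time $t$, and within $n^{0.46}$ of $y$ after time $n-t$. The same holds for $B'$ if $x',y'\in W\cap\Z^r$.
\end{lemma}

\begin{proof}
For independent bridges, the second claim fails with probability $O(re^{-cn^{0.02}})$. By Lemma~\ref{lem:K}, conditioning on non-intersection multiplies this by at most $e^{Cr^2\log n}$.

For the first claim, the Markov property reduces us to the positions $(z,z')$ at times $t$ and $n-t$. For $B^{x,y}$ they have density
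\[
\Delta(z)^2\Delta(z')^2\,\frac{K_t(x,z)K_{n-2t}(z,z')K_t(z',y)}{K_n(x,y)}.
\]
For $B'$ the same formula holds with $K_{t-s}(x',z)$, $K_{t-n+s'}(z',y')$ and $K_{s'-s}(x',y')$ in place of the factors involving $x$ or $y$. Suppose that $|z-x|,|z'-y|\le n^{0.46}$. By Lemma~\ref{lem:K} and \eqref{eq:Kstable}, the ratio of the two densities is then
\[
1+O\big(rn^{0.41+0.46-0.9}+rn^{0.8+0.92-1.8}+n^{-0.05}\big)=1+O(n^{-0.02}).
\]
This set has probability $1-O(n^{-0.01})$ under $B^{x,y}$, which concludes the proof.
\end{proof}

\section*{Appendix: aperiodicity of the renewal representation}

We rerun the construction of Ott and Velenik \cite[Section 4 and Appendix C]{OV}, to show that the measures in Theorem~\ref{thm:OZ} can be chosen so that its last sentence holds.

Put $\mu^y=e^{\tau\col y}\phi[\cC_0\in\cdot\,,0\lra y]$. A vertex $z$ of a cluster $C$ is a \emph{cone point} if $0<\col z<\col y$ and $C\subset(z-\cY)\cup(z+\cY)$. For every $y$, the clusters with fewer than $c|y|$ cone points have $\mu^y$-mass at most $Ce^{-c|y|}$. For $|\hgt y|\le\delta\col y$ this follows from \cite[Theorem 2.1]{IOVW}. For other $y$ the whole mass is that small, by strict convexity of the inverse correlation length \cite{CIV}.

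Cut $C$ at its cone points into pieces $\gamma_0,\dots,\gamma_k$. Let $V_j$ be the set of vertices of $\gamma_j$ that are not in $\gamma_{j-1}$. For $0\le i\le j$ put
\[
\vartheta_{j,i}=\frac{\Theta(V_{j-i}\cup\dots\cup V_j)}{\Theta(V_{j-i}\cup\dots\cup V_{j-1})},\qquad\vartheta_{j,-1}=0.
\]
By FKG, $\vartheta_{j,i}$ increases with $i$. Lemma~\ref{lem:loc}, finite energy and the cone conditions give $\vartheta_{j,i}\ge\exp(-Ce^{-ci})\vartheta_{j,j}$. Attach independent marks $I_j$ to the pieces, with $\PP[I_j\le i]=\vartheta_{j,i}/\vartheta_{j,j}$. By \eqref{eq:weight}, a marked cluster has weight
\[
\prod_je^{\tau\col X(\gamma_j)}\,\wt(\gamma_j)\,(\vartheta_{j,I_j}-\vartheta_{j,I_j-1}).
\]
Call the junction before $\gamma_j$ a renewal if $j'-I_{j'}\ge j$ for all $j'\ge j$. The weight factorises over the blocks between renewals. Summing over the marks in the first block, an intermediate block and the last block defines $\rho_L$, $\mathbf p$ and $\rho_R$.

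Read from right to left, the overshoot of the marks evolves by $R\mapsto\max(R-1,I_j)$, and renewals are its zeros. The marks have uniformly exponential tails and vanish with probability bounded below. So a string of $k$ pieces has no renewal with probability at most $Ce^{-ck}$. By finite energy, the weight of a block of displacement $y$ is at most $C$ times its $\mu^y$-mass times such a probability. Together with the estimate on cone points, this gives the exponential tails and the error term in Theorem~\ref{thm:OZ}.

The total mass of $\mathbf p$ is $1$. Otherwise $\sum_ze^{\tau n}\phi[0\lra(n,z)]$ would grow or decay exponentially in $n$, which contradicts \eqref{eq:OZ1}, \eqref{eq:tau} and exponential decay.

Finally, a diamond piece without cone points and with mark $0$ is a block by itself, so $\mathbf p$ charges it. The horizontal edge and the path going right, up and right are such pieces. Their displacements $(1,0)$ and $(2,1)$ generate $\Z^2$.

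\end{document}
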